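\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\zz}{\langle z\rangle}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Vol}{Vol}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Translators under flows by powers of Gauss curvature]{Translators under flows by powers of Gauss curvature: the remaining powers and higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the surfaces that translate under the flow by the power $\alpha$ of the Gauss curvature for $\frac14<\alpha\le\frac12$. This completes the list of translators in $\R^3$ for all positive powers. In this range a translator is determined by its lowest point and its second fundamental form there, and the moduli space is homeomorphic to $\R^5$. The non-rotational translators are entire graphs if $\alpha\le\frac13$ and lie in slabs if $\alpha>\frac13$.

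In every dimension, we prove that translators have unique homogeneous blow-downs for all sub-affine-critical powers, and that the classification by second fundamental forms holds near the affine-critical power. In $\R^{n+1}$ with $n\ge3$, this classification fails for $\frac13<\alpha<\frac12$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\alpha>0$ and $n\ge2$. The $\alpha$-Gauss curvature flow ($\alpha$-GCF) moves a complete convex hypersurface in $\R^{n+1}$ with velocity $-K^\alpha\nu$, where $K$ is the Gauss curvature and $\nu$ is the outer unit normal. A \emph{translator} is a hypersurface on which the flow acts by translations. After a rotation and a dilation it satisfies
\[
K^\alpha=\langle-\nu,e_{n+1}\rangle .
\]
We disregard vertical cylinders, on which both sides vanish. Any other translator bounds the epigraph of a lower semicontinuous convex function $u$, its \emph{profile}. On the \emph{domain} $\Omega=\operatorname{int}\{u<\infty\}$, the profile solves
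\[
\det D^2u=(1+|Du|^2)^{q/2},\qquad q:=n+2-\tfrac1\alpha .
\]
We assume no regularity. Translators are understood in the Alexandrov sense of Urbas \cite{U98} (see also \cite[Section 2]{CCKreg}), which in terms of $u$ reads
\begin{equation}\label{eq:weak}
\int_{\p u(E)}(1+|x|^2)^{-q/2}\,dx=|E\cap\Omega|\qquad\text{for all Borel sets }E\subset\R^n .
\end{equation}

Two powers play a special role. At the affine-critical power $\alpha=\frac1{n+2}$ we have $q=0$, and the translators are paraboloids by the theorem of J\"orgens, Calabi and Pogorelov. Above $\alpha=\frac12$ the density in \eqref{eq:weak} is integrable, and Urbas \cite{U88,U98} classified the translators by their domains.

For $\alpha\le\frac12$, Jian--Wang \cite{JW} constructed infinitely many translators, and they showed that $\Omega=\R^n$ when $\alpha<\frac1{n+1}$. B.~Choi, K.~Choi and S.~Kim \cite{CCK,CCKex,CCKreg} then classified the translators in $\R^3$ for $\alpha<\frac14$. Their proof rests on the homogeneous growth of the profile and on the work of Daskalopoulos--Savin \cite{DS}. To our knowledge, no classification was known for $n=2$ and $\frac14<\alpha\le\frac12$, or for $n\ge3$ and any non-critical $\alpha\le\frac12$.

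The level curves of a translating surface behave like an ancient solution of the flow by the power $\frac{\alpha}{1-\alpha}$ of the curvature. Thus the range $\frac14<\alpha\le\frac12$ is an elliptic counterpart of the problem of ancient ovals. See \cite{DHS,W} for the curve shortening flow, and \cite{BCNSWW} for its powers, where solutions in strips are constructed for powers above $\frac12$.

\subsection{Main results}

We first recall the two known classifications. They are not used in our proofs.

\begin{known}[Large powers \cite{U88,U98}]\label{thm:A}
For $\alpha>\frac12$, the domains of translators are the bounded open convex sets of volume $\int_{\R^n}(1+|x|^2)^{-q/2}dx$. The domain determines the translator up to a vertical translation.
\end{known}

\begin{known}[Sub-affine-critical powers \cite{CCK}]\label{thm:B}
Let $n=2$ and $\frac1{(m+1)^2}\le\alpha<\frac1{m^2}$ for an integer $m\ge2$. Every translator is an entire graph whose rescaled level curves converge to a shrinker. Those asymptotic to a circle form a space homeomorphic to $\R^{2m+1}$. The others form spaces homeomorphic to $\R^{2k-1}\times\Sp^1$, $3\le k\le m$.
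\end{known}

The \emph{tip} of a translator is the point with normal $-e_{n+1}$. The second fundamental form at the tip lies in the set $\mathcal P_n$ of positive definite symmetric matrices with determinant one. The moduli space of all translators carries the topology of local Hausdorff convergence. Our main theorem closes the gap between Theorems \ref{thm:A} and \ref{thm:B}.

\begin{theorem}[Classification]\label{thm:main}
Let $n=2$ and $\frac14<\alpha\le\frac12$. Every translator is a complete, real analytic, strictly convex graph. The map sending a translator to its tip and its second fundamental form at the tip is a homeomorphism from the moduli space onto $\R^3\times\mathcal P_2\cong\R^5$.
\end{theorem}

Up to rigid motions, the translators therefore form one family $\Sigma_t$, $0<t\le1$. Here $\Sigma_t$ has its tip at the origin, with second fundamental form $\diag(t^{-1},t)$. It is symmetric about both vertical coordinate planes, and $\Sigma_1$ is rotationally symmetric.

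\begin{theorem}[Shapes of translators]\label{thm:shape}
Let $n=2$ and $\frac14<\alpha\le\frac12$. For $t<1$, the level curves of $\Sigma_t$ have unbounded aspect ratio. Moreover:
\begin{enumerate}[(i)]
\item If $\alpha\le\frac13$, every translator is an entire graph.
\item If $\alpha>\frac13$, then $\Sigma_t$ is entire only for $t=1$. For $t<1$ its domain is a strip $(-W(t),W(t))\times\R$, and $W:(0,1)\to(0,\infty)$ is an increasing homeomorphism.
\end{enumerate}
\end{theorem}

\begin{table}[ht]
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|}\hline
power & translators in $\R^3$ & reference\\\hline
$0<\alpha<\frac14$ & entire, asymptotic to shrinkers & Theorem \ref{thm:B}\\\hline
$\alpha=\frac14$ & paraboloids & J\"orgens\\\hline
$\frac14<\alpha\le\frac13$ & five parameters, all entire & Theorems \ref{thm:main}, \ref{thm:shape}\\\hline
$\frac13<\alpha\le\frac12$ & five parameters, rotational or in a slab & Theorems \ref{thm:main}, \ref{thm:shape}\\\hline
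$\alpha>\frac12$ & graphs over bounded domains & Theorem \ref{thm:A}\\\hline
\end{tabular}
\medskip
\caption{translating surfaces for all positive powers}
\end{table}

We turn to higher dimensions. For $\alpha<\frac1{n+2}$, B.~Choi \cite{Ch} constructed translators asymptotic to any given closed shrinker. He conjectured that every translator is asymptotic to a shrinker, and moreover belongs to one of his families. We prove the first assertion. This extends the uniqueness of blow-downs in \cite{CCK} to all dimensions.

\begin{theorem}[Uniqueness of blow-downs]\label{thm:blowdown}
Let $n\ge2$, $0<\alpha<\frac1{n+2}$ and $\sigma=\frac{1-2\alpha}{1+(n-2)\alpha}$. Every translator is a smooth entire graph. As $l\to\infty$, the rescaled level sets $l^{-\sigma}\{u=l\}$ converge smoothly to a closed strictly convex shrinker of the $\frac{\alpha}{1-\alpha}$-GCF in $\R^n$.
\end{theorem}

One may ask whether Theorem \ref{thm:main} holds in every dimension for $\frac1{n+2}\le\alpha\le\frac12$. It does hold near the affine-critical power, on both sides of it, but it is false in general.

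\begin{theorem}[Classification near the affine-critical power]\label{thm:near}
For each $n\ge2$ there is $\e_n>0$ such that, if $|\alpha-\frac1{n+2}|\le\e_n$, then the tip and the second fundamental form at the tip define a homeomorphism from the moduli space onto $\R^{n+1}\times\mathcal P_n\cong\R^{n(n+3)/2}$.
\end{theorem}

\begin{theorem}[Cylindrical domains]\label{thm:cyl}
Let $n\ge3$ and $\frac13<\alpha<\frac12$. For every bounded open convex set $\omega\subset\R^{n-1}$ there is a translator with domain $\omega\times\R$. There are distinct translators with the same tip and the same second fundamental form there.
\end{theorem}

\begin{remark}
For $n\ge3$ we do not obtain a classification for all powers. In particular, we do not address the second assertion of the conjecture in \cite{Ch}, and $\e_n$ is not explicit.
\end{remark}

\subsection{Outline}

In Section \ref{sec:prelim} we pass to the Legendre transform $v=u^*$, which is an entire solution of $\det D^2v=(1+|x|^2)^{-q/2}$. In the range of Theorem \ref{thm:main} the non-rotational translators have no homogeneous blow-down, so the spectral method of \cite{CCK} does not apply. We count sign changes instead, in three steps.
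\begin{enumerate}[(1)]
\item For each prescribed Hessian at the origin, we construct a symmetric solution by exhaustion, as in \cite{CW,JW}. Unless it is radial, it degenerates at infinity (Section \ref{sec:model}).
\item Consequently, Dirichlet solutions on large rectangles can have this Hessian only if the rectangles become thin along a sequence.
\item On the long sides of a thin rectangle an arbitrary entire solution is convex, and on the short sides it is large. So its difference with the Dirichlet solution has at most four sign changes on the boundary. This forbids second order contact, and gives uniqueness (Section \ref{sec:class}).
\end{enumerate}
The last step is modelled on the comparison with Scherk's surface by Finn--Osserman \cite{FO}.

In Section \ref{sec:blowdown} we prove Theorem \ref{thm:blowdown} by a monotone energy and the \L ojasiewicz--Simon inequality \cite{Si}, which Andrews \cite{An} used for closed hypersurfaces. Related monotonicity formulas for Monge--Amp\`ere equations appear in \cite{CT,JMSTX}. Section \ref{sec:high} proves Theorem \ref{thm:near} by a three-annulus argument, and Theorem \ref{thm:cyl} by optimal transport and a barrier.

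\section{Preliminary and Notation}\label{sec:prelim}

\subsection{The dual equation}

Let $f(x)=(1+|x|^2)^{-q/2}$ and $d\mu=f\,dx$. By a \emph{solution} we mean a convex Alexandrov solution of
\[
\det D^2v=f .
\]
It is \emph{normalized} if $v(0)=0$ and $Dv(0)=0$, and \emph{unconditional} if it is even in each variable. Its sections are $U_h=\{v<h\}$. We write $a\asymp b$ if $a/b$ lies between positive constants.

We use the standard theory in \cite{F}: solvability, comparison and stability for the Dirichlet problem, Alexandrov's estimate, and the following two facts.
\begin{enumerate}[(R1)]
\item Where the right-hand side lies between positive constants, a contact set with a supporting plane is a single point or has no extreme point. If $n=2$, it is a single point. In particular, entire solutions and solutions with constant boundary values are strictly convex.
\item A strictly convex solution with positive right-hand side is $C^2$, smooth or analytic when the right-hand side is Lipschitz, smooth or analytic. Locally uniform convergence to a strictly convex limit is smooth convergence, provided the right-hand sides converge smoothly to a positive function.
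\end{enumerate}
If $\phi$ is convex on a box $T$ and $\det D^2\phi\ge\lambda$, then bounding the gradient on the concentric half-size box gives
\begin{equation}\label{eq:osc}
(\osc_T\phi)^n\ge c(n)\,\lambda\,|T|^2 .
\end{equation}

\begin{lemma}[Duality]\label{lem:dual}
Suppose that $q\le\frac12$, or that $n=2$ and $q\le2$. Then $u\mapsto u^*$ is a bijection from the profiles of translators onto the entire solutions. If $q\le\frac12$, there is $\delta>0$, depending only on $n$ and a lower bound for $q$, such that every normalized entire solution satisfies
\begin{equation}\label{eq:doubling}
v((1+\delta)x)\le2v(x).
\end{equation}
\end{lemma}

\begin{proof}
For any $q$, the transform of an entire solution satisfies \eqref{eq:weak} by a change of variables. Conversely, let $u$ satisfy \eqref{eq:weak} and let $v=u^*$. Since $u$ is differentiable almost everywhere in $\Omega$, we have $|\p v(F)|=\mu(F\cap\{v<\infty\})$ for all Borel sets $F$. It remains to show that $v$ is finite.

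Let $n=2$ and $q\ge0$, so that $\det D^2u\ge1$. If $v$ is not finite, then $u$ is not superlinear. After a rotation, there is $\kappa$ such that $u-\kappa y_1$ is nonincreasing in $y_1$ and is $o(y_1)$ along the rays in the direction $e_1$. Fix $y_0\in\Omega$ and a small $b$. By convexity, the oscillation of $u-\kappa y_1$ on $y_0+[0,\rho]\times[-b,b]$ is $o(\rho)$. This contradicts \eqref{eq:osc}.

Let $q\le\frac12$. Then $\mu(E)\le C\mu(\frac12E)$ for every ellipsoid $E$, where $\frac12E$ is concentric with $E$. Indeed, after mapping $E$ to $B_1$, the density is a multiple of $P^{-q/2}$ for a quadratic polynomial $P\ge0$ with $\max_{B_1}P=1$. The Remez inequality $|\{P<\e\}\cap B_1|\le C\sqrt\e$ shows that its integrals over $B_1$ and $B_{1/2}$ are comparable.

Subtract an affine function with slope in $\Omega$, so that $v$ is coercive with minimum $v(x_0)=0$. Rescale a section so that $h=1$ and $B_1\subset U_h\subset B_n$. Then $\p v(B_{1/2})\subset B_2$, so the doubling property bounds $|\p v(\overline{U_h})|$. Alexandrov's estimate, whose proof by a cone also applies to extended-valued functions, shows that $U_{h/2}$ has distance at least $c$ from $\p U_h$. Hence $x_0$ is an interior point of $U_h$, and $x_0+(1+\delta)(U_{h/2}-x_0)\subset U_h$ for all $h$. This proves that $v$ is finite, and gives \eqref{eq:doubling}.
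\end{proof}

Under this bijection $\Omega=Dv(\R^n)$, the tip is $(Dv(0),-v(0))$, and the second fundamental form at the tip is $D^2v(0)^{-1}$. Convergence of translators is equivalent to locally uniform convergence of $v$, and hence to smooth convergence.

\subsection{Level sets}

\begin{lemma}\label{lem:proper}
If $q\le2$ and $v$ is an entire solution, then $x\cdot Dv-v\to\infty$ as $|x|\to\infty$. Hence $u\to\infty$ at $\p\Omega$, and the translator is a complete graph.
\end{lemma}

\begin{proof}
The function increases along rays, so it suffices to show that it is unbounded on each ray. Suppose it is bounded on $\R_+e_1$. Then $v(\rho e_1)-\kappa\rho$ is bounded for some $\kappa$. By convexity, $v-\kappa x_1$ decreases as $x_1\to\infty$ to a finite convex function of $(x_2,\dots,x_n)$.

Take a cube $Q$ of side $b$ about a point where this limit is twice differentiable. After subtracting an affine function, the oscillation of $v$ on $[\rho,2\rho]\times Q$ is at most $Cb^2$ for large $\rho$. Since $f\ge c\rho^{-2}$ there, \eqref{eq:osc} gives $b^{2n}\ge cb^{2n-2}$. This is false for small $b$.
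\end{proof}

Let $v$ be normalized and entire, with $q\le2$. For $l>0$, let $S(l,\theta)$, $\theta\in\Sp^{n-1}$, be the support function of $K_l=\{u\le l\}$. Let $r(l,\theta)$ be the radius at which $x\cdot Dv-v=l$ on the ray $\R_+\theta$. It is increasing in $l$, and it is the value of $|Du|$ at the point of $\p K_l$ with normal $\theta$. Regarding $f$ as a function of the radius, put
\[
M(r)=\int_0^rf(\rho)\rho^{n-1}d\rho,\qquad N(r)=\int_0^rf(\rho)\rho^{n}d\rho .
\]
Writing $dy=f\,dx$ in the coordinates $(l,\theta)$, we obtain
\begin{equation}\label{eq:level}
S_l=\frac1r,\qquad \det(\nabla^2S+SI)=\p_lN(r),\qquad |K_l|=\int_{\Sp^{n-1}}M(r)\,d\theta .
\end{equation}

\subsection{Unconditional solutions}

Here the constants depend on $n$ and a bound for $|q|$.

\begin{lemma}[Sections]\label{lem:sections}
Let $v$ be a normalized unconditional solution. Suppose that $U_h$ is bounded, with semi-axes $a_1,\dots,a_n$, and that $v=h$ on $\p U_h$. Then
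\[
h^n\asymp a_1\cdots a_n\,\mu(U_h)\qquad\text{and}\qquad(1+\delta)U_{h/2}\subset U_h .
\]
\end{lemma}

\begin{proof}
The set $Dv(U_h)$ contains $\{\sum a_i|y_i|<h\}$. On $\frac12U_h$ we have $|v_i|\le2h/a_i$, and $\mu(U_h)\le2^{n+|q|}\mu(\frac12U_h)$. This proves the first claim. It says that $h^{-1}v(a_1x_1,\dots,a_nx_n)$ has bounded Monge--Amp\`ere mass on its unit section, so the second claim follows from Alexandrov's estimate.
\end{proof}

\begin{lemma}[Compactness]\label{lem:compact}
Let $v\in C(\overline D)$ be a normalized unconditional solution on a bounded convex domain, with $|D^2v(0)|\le\Lambda$. Let $H=\min_{\p D}v$, and suppose that $R=\sup_{U_H}|x|\ge1$. Then $H\ge c(\Lambda)R$. Any sequence of such solutions with $R\to\infty$ subconverges smoothly to an entire solution.
\end{lemma}

\begin{proof}
Choose $h_0\le H$ with $\sup_{U_{h_0}}|x|=1$, and let $a_i$ be the semi-axes of $U_{h_0}$. On this section $f\asymp1$, so $h_0^n\asymp(a_1\cdots a_n)^2$. Interior estimates for $h_0^{-1}v(a_1x_1,\dots,a_nx_n)$ give $v_{ii}(0)\asymp h_0/a_i^2$. Since $\det D^2v(0)=1$, the numbers $h_0$ and $a_i$ are comparable to $1$, depending on $\Lambda$.

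Convexity gives $H\ge h_0R$. Lemma \ref{lem:sections} gives $U_{2^kh_0}\supset(1+\delta)^kU_{h_0}$ whenever $2^kh_0\le H$. So the sequence is locally bounded on domains exhausting $\R^n$.
\end{proof}

For a box $T=\prod(-a_i,a_i)$, let $\varphi_T$ be the normalized solution on $T$ which equals a constant $H_T$ on $\p T$. It is unconditional.

\begin{lemma}[Boxes]\label{lem:box}
For every $R\ge1$ and every diagonal $A\in\mathcal P_n$, there is a box with $\sum a_i^2=R^2$ and $D^2\varphi_T(0)=A$. In particular, there is a normalized unconditional entire solution with $D^2v(0)=A$.
\end{lemma}

\begin{proof}
Let $V=\{\tau\in\R^n:\sum\tau_i=0\}$. For $\tau\in V$, take the box with $\sum a_i^2=R^2$ and $a_i$ proportional to $e^{\tau_i}$. Set $F_q(\tau)=(\log\p_{ii}\varphi_T(0))_i\in V$. This is continuous in $(q,\tau)$, and $F_0(\tau)=-2\tau$ by affine invariance.

As $|\tau|\to\infty$, Lemma \ref{lem:sections} gives $H_T\to0$. Hence $|F_q(\tau)|\to\infty$ by Lemma \ref{lem:compact}, uniformly for bounded $q$. So $F_q$ is properly homotopic to $F_0$ and is onto. For the last claim, let $R\to\infty$.
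\end{proof}

\section{Model translators in three-space}\label{sec:model}

In this section and the next, $n=2$ and $0<q\le2$. Thus $\alpha=\frac13$ corresponds to $q=1$. We put $m(\rho)=\mu(B_\rho)^{1/2}$. Then $m\to\infty$, and $m(\lambda\rho)\le\lambda m(\rho)$ for $\lambda\ge1$. We write $v_\theta=x_1v_2-x_2v_1$.

\subsection{Construction}

\begin{proposition}\label{prop:model}
For each $t\in(0,1]$ there is a normalized unconditional entire solution $v^t$ with $D^2v^t(0)=\diag(t,t^{-1})$ which satisfies, in the first quadrant,
\begin{equation}\label{eq:four}
v_\theta\ge0\qquad\text{and}\qquad\p_\theta(x\cdot Dv-v)\ge0 .
\end{equation}
\end{proposition}

\begin{proof}
For $t=1$ we take the radial solution. Let $t<1$. For $R\ge1$ and $\lambda\ge0$, let $v$ be the solution on $B_R$ with boundary values $\lambda x_2^2$. It is unconditional, and it is smooth up to the boundary by \cite{CNS}. The function $w=v_\theta$ solves $v^{ij}w_{ij}=0$, and it equals $2\lambda x_1x_2$ on the boundary of the quarter disc $Q$.

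We claim that $x\cdot Dw-w\ge0$ in $Q$. Otherwise $w$ has a tangent plane $\ell$ at some point of $Q$ with $\ell(0)>0$. For $\delta>0$, consider $\phi=w-\ell-\delta$ on $\p Q$. On the two radii, $\phi$ is affine and negative at the origin. On the arc, $\phi_{\theta\theta}+\phi=-3\lambda R^2\sin2\theta-\ell(0)-\delta<0$, so $\phi$ is positive on an interval at most. Hence $\{\phi>0\}\cap\p Q$ is connected or empty. This contradicts Lemma \ref{lem:nodal}, applied to $\ell-w$ with $k=1$.

So $w/|x|$ is nondecreasing along rays, and \eqref{eq:four} holds. In particular $v_{11}(0)\le1$, with equality when $\lambda=0$. The function $\lambda x_2^2+(|x|^2-R^2)/(4\lambda)$ is a subsolution, so $H=-v(0)\le R^2/(4\lambda)$. By Lemma \ref{lem:compact}, $v_{11}(0)\to0$ as $\lambda\to\infty$. Hence $v_{11}(0)=t$ for some $\lambda$. Now let $R\to\infty$ and apply Lemma \ref{lem:compact} to $v-v(0)$.
\end{proof}

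\subsection{Widths of level curves}

Let $v=v^t$. By \eqref{eq:four}, $r(l,\theta)$ is nonincreasing for $\theta\in[0,\frac\pi2]$. Put
\begin{gather*}
\xi=S(l,0),\quad\zeta=S(l,\tfrac\pi2),\quad r_0=r(l,0),\quad r_1=r(l,\tfrac\pi2),\\
X=\int_0^l\xi,\qquad Y=\int_0^l\zeta,\qquad W=\lim_{l\to\infty}\xi .
\end{gather*}
By \eqref{eq:level}, $\xi'=1/r_0\le1/r_1=\zeta'$, and $\xi,\zeta$ are concave. Hence $\xi\le\zeta$, $\frac12l\xi\le X\le l\xi$ and $\frac12l\zeta\le Y\le l\zeta$. Since $\xi\zeta\asymp|K_l|\to\infty$, we have $\zeta\to\infty$. Therefore $\Omega=(-W,W)\times\R$, where $W=\infty$ is allowed.

We integrate $S_{\theta\theta}+S=\p_lN(r)$ against $\sin\theta$ and $\cos\theta$, and then in $l$. This gives
\begin{equation}\label{eq:XY}
X=\int_0^{\pi/2}N(r)\sin\theta\,d\theta,\qquad Y=\int_0^{\pi/2}N(r)\cos\theta\,d\theta .
\end{equation}
In particular $N(r_1)\le X\le Y\le N(r_0)$.

\begin{lemma}\label{lem:width}
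We have $N(r_0)/N(r_1)\ge(Y/X)^2$. If $q>1$ and $\beta=\frac{q-1}{3-q}$, there is $C_0=C_0(q)$ such that
\begin{equation}\label{eq:slab}
\xi(l)^{-\beta}-C_0\,\zeta(l)^{-\beta}\le W^{-\beta}\le\xi(l)^{-\beta}\qquad\text{whenever }r_1(l)\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Lambda=Y/X\ge1$. By \eqref{eq:XY}, $\int_0^{\pi/2}N(r)(\cos\theta-\Lambda\sin\theta)\,d\theta=0$. The positive and negative parts of $\cos\theta-\Lambda\sin\theta$ have integrals $\sqrt{1+\Lambda^2}-\Lambda$ and $\sqrt{1+\Lambda^2}-1$. Hence
\[
\frac{N(r_0)}{N(r_1)}\ge\frac{\sqrt{1+\Lambda^2}-1}{\sqrt{1+\Lambda^2}-\Lambda}=\Lambda^2\,\frac{\sqrt{1+\Lambda^2}+\Lambda}{\sqrt{1+\Lambda^2}+1}\ge\Lambda^2 .
\]
For $r\ge1$ we have $N(r)\asymp r^{3-q}$. So $\xi'/\zeta'=r_1/r_0\le C_0(\xi/\zeta)^{1+\beta}$ once $r_1\ge1$. This says that $\xi^{-\beta}-C_0\zeta^{-\beta}$ is nondecreasing, and \eqref{eq:slab} follows.
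\end{proof}

\subsection{Degeneration at infinity}

\begin{proposition}\label{prop:degenerate}
Let $v=v^t$ with $t<1$. Then
\begin{enumerate}[(a)]
\item $\limsup_{\rho\to\infty}\dfrac{v(\rho e_2)}{\rho\,m(\rho)}=\infty$;
\item $\limsup_{l\to\infty}\zeta/\xi=\infty$;
\item if $q>1$, then $W<\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:slab}, (b) implies (c). Let $a\ge b$ denote the semi-axes of $U_h$, so that $h=v(be_2)$ and $B_b\subset U_h\subset B_a$.

\smallskip
\emph{Step 1: (a) for $q<2$.} If (a) fails, then $0\le v\le C|x|^\gamma$ for $|x|\ge1$, where $\gamma=2-q/2$. By (R1) and (R2), the functions $\rho^{-\gamma}v(\rho x)$ subconverge smoothly away from the origin as $\rho\to\infty$. The limits solve $\det D^2\bar v=|x|^{-q}$ there.

The ratio $\Gamma=(v_1/x_1)/(v_2/x_2)$ is smooth and positive, also on the axes, and it is invariant under this rescaling. Let $\Gamma_*=\liminf_{|x|\to\infty}\Gamma$. Then there is a limit $\bar v$ whose ratio satisfies $\bar\Gamma\ge\Gamma_*$, with equality at some $\bar x\ne0$ in the closed first quadrant. For any constant $\kappa$, differentiating the equation gives
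\begin{equation}\label{eq:shear}
v^{ij}\p_{ij}(x_2v_1-\kappa x_1v_2)=-q(1-\kappa)\frac{x_1x_2}{1+|x|^2}.
\end{equation}
The same holds for $\bar v$, with $|x|^2$ in the denominator.

Suppose $\Gamma_*<1$. Then $\Phi=x_2\bar v_1-\Gamma_*x_1\bar v_2=x_1\bar v_2(\bar\Gamma-\Gamma_*)$ is a nonnegative strict supersolution in the quadrant. But $\Phi$ and $D\Phi$ vanish at $\bar x$. This contradicts the strong maximum principle or Hopf's lemma. So $\Gamma_*\ge1$.

For $\kappa<1$, the supersolution in \eqref{eq:shear} is now nonnegative on the boundary of every large quarter disc, and hence inside. Thus $\Gamma\ge1$ everywhere, which contradicts $\Gamma(0)=t^2$.

\smallskip
\emph{Step 2: (a) implies (b).} If (b) fails, then $\zeta\le C\xi$ for all $l>0$. Since $v(\rho e_1)=\sup_l(\rho\xi-l)$ and $v(\rho e_2)=\sup_l(\rho\zeta-l)$, we get $a\le Cb$. Lemma \ref{lem:sections} then gives $h\le Cb\,m(b)$, so (a) fails.

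\smallskip
\emph{Step 3: (b) for $q=2$.} Here $N(r)=r-\arctan r$. Thus $X''=1/r_0\le1/X$, which integrates to $X\le Cl\sqrt{\log l}$ for large $l$. The function $Y-X$ is convex, vanishes at $0$, and is positive for small $l$ because $t<1$. So $Y-X\ge cl$ for $l\ge1$. Hence $\Lambda=Y/X\ge1+c/\sqrt{\log l}$.

For large $r$ we have $rN'/N\le\frac32$ and $N\ge r/2$. By Lemma \ref{lem:width}, $r_0/r_1\ge\Lambda^{4/3}$ for large $l$, and therefore
\[
(X^2\Lambda')'=XY''-YX''=\frac X{r_1}\Big(1-\frac{\Lambda r_1}{r_0}\Big)\ge\frac12\big(1-\Lambda^{-1/3}\big).
\]
The right-hand side is at least $c/\sqrt{\log l}$, so $\Lambda'>0$ eventually. From then on the right-hand side is at least a positive constant. Hence $X^2\Lambda'\ge cl$ and $\Lambda'\ge c/(l\log l)$. Thus $\Lambda\to\infty$, which gives (b).

\smallskip
\emph{Step 4: (a) for $q=2$.} By (c), $h\le Wa$. By Lemma \ref{lem:sections}, $h^2\ge c\,ab\,m(b)^2$. Hence $h\ge cW^{-1}b\,m(b)^2$, and (a) follows.
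\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:shape}}\label{sec:class}

The next lemma is all that we need to know about the growth of an arbitrary solution.

\begin{lemma}\label{lem:cone}
For each $\delta\in(0,1)$ there is $c_\delta>0$ with the following property. If $v$ is a normalized entire solution, $\rho>0$, and $e,e'$ are unit vectors with $|\det(e,e')|\ge\delta$, then
\[
L:=\max\{v(\rho e),v(\rho e')\}\ge c_\delta\,\rho\,m(\rho).
\]
\end{lemma}

\begin{proof}
By convexity, $0\le v(se+s'e')\le L(s+s')/\rho$ for $s,s'\ge0$ with $s+s'\le\rho$. Hence $|Dv|\le CL/(\delta\rho)$ on
\[
G=\{se+s'e':\ s'/2\le s\le2s',\ s+s'\le\rho/2\}.
\]
So $\mu(G)\le C(L/\delta\rho)^2$. The set $G$ contains a circular sector about the origin with angle $c(\delta)$ and radius $c(\delta)\rho$. Thus $\mu(G)\ge c'(\delta)m(\rho)^2$.
\end{proof}

The difference $w$ of two solutions satisfies $a^{ij}w_{ij}=0$, where $(a^{ij})$ is the cofactor matrix of the sum of their Hessians. So Lemma \ref{lem:nodal} applies to it.

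\begin{proposition}[No second order contact]\label{prop:contact}
Let $t\in(0,1]$ and let $v$ be an entire solution. Then either $v-v^t$ is affine, or $D^2v\ne D^2v^t$ at every point.
\end{proposition}

\begin{proof}
For a rectangle $T$, let $R_T$ be its circumradius and let $\epsilon_T\le1$ be the ratio of its sides. Lemma \ref{lem:sections} gives
\begin{equation}\label{eq:height}
H_T\le C\sqrt{\epsilon_T}\,R_T\,m(R_T).
\end{equation}

\emph{Step 1: the rectangles become thin.} Let $t<1$. For each $R\ge1$, Lemma \ref{lem:box} gives a rectangle $T$ with $R_T=R$ and $D^2\varphi_T(0)=\diag(t,t^{-1})$. We claim that $\liminf_{R\to\infty}\epsilon_T=0$.

Otherwise both half-sides of $T$ are at least $cR$ for all large $R$. By Proposition \ref{prop:degenerate}(a) and \eqref{eq:height}, there is a large $R$ with $v^t(cRe_2)>H_T$. Since $v^t$ is unconditional, $w=v^t-\varphi_T$ is positive on the horizontal sides of $T$. It is convex on each vertical side. So $\{w<-\delta\}\cap\p T$ has at most two components for every $\delta>0$. But $w\not\equiv0$ vanishes to order at least three at the origin. This contradicts Lemma \ref{lem:nodal} with $k=2$.

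By the claim, and a diagonal argument when $t=1$, for each $t\in(0,1]$ there are rectangles $T_j$ with
\[
R_j:=R_{T_j}\to\infty,\qquad\epsilon_{T_j}\to0,\qquad D^2\varphi_{T_j}(0)\to\diag(t,t^{-1}).
\]
By Lemma \ref{lem:compact}, we may assume that $\varphi_{T_j}$ converges to an entire solution $\varphi$.

\smallskip
\emph{Step 2: comparison with an arbitrary solution.} We may assume that $v$ is normalized. Let $\ell$ be an affine function, and fix a small $\delta>0$. By Lemma \ref{lem:cone}, the directions $e$ with
\[
v(\tfrac12R_je)<\tfrac14c_\delta R_j\,m(R_j)
\]
lie within the angle $2\delta$ of a single line. The short sides of $T_j$ lie outside $B_{R_j/2}$ and within the angle $\epsilon_{T_j}$ of the long axis. For large $j$, we can therefore rotate $T_j$ by an angle at most $6\delta$ so that $v\ge\frac14c_\delta R_jm(R_j)$ on its short sides.

On the rotated rectangle, both $H_{T_j}$ and $\ell$ are $o(R_jm(R_j))$, by \eqref{eq:height} and $m\to\infty$. Letting $\delta\to0$ slowly, we obtain rotations $O_j\to I$ such that
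\[
w_j=v-\ell-\varphi_{T_j}\circ O_j^{-1}
\]
is positive on the short sides of $O_jT_j$. It is convex on each long side, and $w_j\to v-\ell-\varphi$. By Lemma \ref{lem:nodal}, either $v-\ell-\varphi\equiv0$, or it vanishes to order at most two at every point.

Since $\ell$ is arbitrary, either $v-\varphi$ is affine or $D^2v\ne D^2\varphi$ everywhere. Taking $v=v^t$ shows that $\varphi=v^t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemmas \ref{lem:dual} and \ref{lem:proper}, translators correspond to entire solutions, and they are complete analytic strictly convex graphs. After subtracting an affine function and rotating, a solution is normalized with Hessian $\diag(t,t^{-1})$ at the origin. By Proposition \ref{prop:contact}, it equals $v^t$.

Together with Proposition \ref{prop:model}, this shows that $v\mapsto(v(0),Dv(0),D^2v(0))$ is a bijection onto $\R^3\times\mathcal P_2$. It is continuous by (R2). Its inverse is continuous by uniqueness and Lemma \ref{lem:compact}, applied on large sections.
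\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shape}]
The surface $\Sigma_t$ corresponds to $v^t$, so the first claim is Proposition \ref{prop:degenerate}(b). Also $W(1)=\infty$, because $\xi=\zeta$ when $t=1$.

(i) Let $q\le1$ and suppose that $W<\infty$. Let $l$ be large, so that $N(r)\asymp r^{3-q}$ and $M(r)\asymp r^{2-q}$. By \eqref{eq:XY} and $X\le Wl$,
\begin{equation}\label{eq:weighted}
\int_0^{\pi/2}r^{3-q}(\zeta^{-1}+\theta)\,d\theta\le C\Big(\frac{X+Y}\zeta+X\Big)\le Cl .
\end{equation}
Since $\int_0^{\pi/2}(\zeta^{-1}+\theta)^{q-2}d\theta\le C\zeta^{1-q}\log\zeta$, H\"older's inequality gives
\[
c\zeta\le|K_l|\le C\int_0^{\pi/2}r^{2-q}d\theta\le C\big(l^{2-q}\zeta^{1-q}\log\zeta\big)^{1/(3-q)} .
\]
As $\zeta\le Cl$, this yields $\zeta^2\le Cl^{2-q}\log l$.

Let $\Delta=\xi(l)-\xi(l/2)$. By concavity in $l$, and since $\xi\cos\theta\le S\le\xi\cos\theta+\zeta\sin\theta$,
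\[
\frac l{2r(l,\theta)}\le S(l,\theta)-S(l/2,\theta)\le\Delta+\zeta\theta .
\]
Thus $r\ge l/(4\Delta)$ for $0\le\theta\le\Delta/\zeta$. Inserting this in \eqref{eq:weighted} gives $\Delta^{2-q}\ge cl^{2-q}\zeta^{-2}\ge c/\log l$. Hence $\Delta\ge c/\log l$. Summing over $l=2^k$ contradicts $W<\infty$.

(ii) Let $q>1$. By Proposition \ref{prop:degenerate}(c), $W(t)<\infty$ for $t<1$. Let $t<t'$ and $w=v^{t'}-v^t$. On the $x_1$-axis both Hessians are diagonal with the same determinant, and they differ by Proposition \ref{prop:contact}. So $w_{11}$ has no zero there, and it is positive. Since $W=\lim_{\rho\to\infty}v_1(\rho e_1)$, we get $W(t)<W(t')$.

For fixed $l$, the numbers $\xi,\zeta,r_1$ depend continuously on $t$, and $\zeta,r_1\to\infty$ as $l\to\infty$. So \eqref{eq:slab} shows that $W^{-\beta}$ is continuous on $(0,1]$. In particular $W(t)\to\infty$ as $t\to1$.

Finally let $t\to0$. Then $v^t(e_2)=\max_{B_1}v^t\to\infty$, since otherwise (R1) and (R2) would bound $D^2v^t(0)$ along a sequence. Choose $l$ with $r_1(l)=1$. Then $\zeta=v^t_2(e_2)\ge v^t(e_2)\to\infty$ and $l=\zeta-v^t(e_2)\le\zeta$. Since $q>1$, we have $M\le CN^\kappa$ on $[1,\infty)$ for some $\kappa\in(0,\frac12)$. By Jensen's inequality and \eqref{eq:XY},
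\[
\xi\zeta\le|K_l|\le C(X+Y)^\kappa\le C\zeta^{2\kappa}.
\]
Hence $\xi\to0$, and \eqref{eq:slab} gives $W(t)\to0$.
\end{proof}

\section{Proof of Theorem \ref{thm:blowdown}}\label{sec:blowdown}

Here $n\ge2$ and $p:=-q>0$. By Lemma \ref{lem:dual}, we may assume that $v=u^*$ is a normalized entire solution. Put
\[
k=n+1+p=\tfrac1\alpha-1,\qquad\lambda=\frac k{n\sigma+1},\qquad\e=(1-\sigma)\min\{1,p\}.
\]
Then $(k-1)(1-\sigma)=n\sigma$ and $\frac n{k-1}+\frac1k=\frac1{\lambda\sigma}$. For $s=\log l\ge0$, define
\[
g(s,\theta)=l^{-\sigma}S(l,\theta),\qquad z=\sigma g+g_s=l^{1-\sigma}/r .
\]
Unmarked integrals and norms are over $\Sp^{n-1}$, the norms being in $L^2$.

\begin{lemma}[Monotone energy]\label{lem:energy}
The energy
\[
E(s)=\lambda\sigma\,l^{-n\sigma-1}\int S\,N(r)+\frac{\sigma^{-k}}{k-1}\int g^{1-k}
\]
satisfies $l^{-n\sigma}|K_l|\le C(1+E)$ and
\begin{equation}\label{eq:mono}
E'\le-\int g_s\big((\sigma g)^{-k}-z^{-k}\big)+Ce^{-\e s}(1+E).
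\end{equation}
The integrand in \eqref{eq:mono} is nonnegative.
\end{lemma}

\begin{proof}
Let $P=l^{-n\sigma-1}\int SN(r)$. By \eqref{eq:level} and $\int S\det(\nabla^2S+SI)=n|K_l|$,
\[
P'=-(n\sigma+1)P+l^{-n\sigma}\int\Big(\frac{N(r)}r+nM(r)\Big).
\]
We have $r^p\le f(r)\le r^p+C(1+r)^{p-\min\{1,p\}}$. The lower bound gives $P\ge\frac1k\int gz^{-k}$. The upper bound then gives
\[
\lambda\sigma P'\le\int(z^{1-k}-\sigma gz^{-k})+Ce^{-\e s}\Big(1+\int z^{1-k}\Big),
\]
and also $l^{-n\sigma}|K_l|\le C(1+\int z^{1-k})$. Now $z^{1-k}-\sigma gz^{-k}=g_sz^{-k}$, and the second term of $E$ has derivative $-\int g_s(\sigma g)^{-k}$. Finally, $z^{1-k}\le gz^{-k}+g^{1-k}$ gives $\int z^{1-k}\le CE$.
\end{proof}

\begin{lemma}[Growth rate]\label{lem:growth}
For $s\ge0$, all derivatives of $g$ are bounded, and $g$, $z$ and $\nabla^2g+gI$ have positive lower bounds.
\end{lemma}

\begin{proof}
By \eqref{eq:mono}, $E$ is bounded. So $L=l^{-\sigma}K_l$ has bounded volume, and its polar body $L^\circ$ satisfies
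\[
\int_{L^\circ}|x|^pdx=\frac1{k-1}\int g^{1-k}\le C .
\]
By convexity, the left-hand side is at least $c\,|L^\circ|\max_{L^\circ}|x|^p$. Also $|L||L^\circ|\ge c(n)$. Hence $L^\circ$ is bounded, so $L$ contains a fixed ball. The volume bound then shows that $L$ is bounded.

Thus $u$ is entire, $u\asymp|y|^{1/\sigma}$, and $v\asymp|x|^\gamma$ at infinity, where $\gamma=1/(1-\sigma)$. Any limit of $\rho^{-\gamma}v(\rho x)$ as $\rho\to\infty$ is comparable to $|x|^\gamma$ and solves $\det D^2\bar v=|x|^p$. Its contact sets are compact. One that is not a point would have a nonzero extreme point, which (R1) excludes. By (R2), the rescalings are smoothly precompact away from the origin, and the limits have positive Hessians. This gives the bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:blowdown}]
Let $\Vol(g)$ be the volume of the body with support function $g$. Consider the following functional and its $L^2$-gradient:
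\begin{gather*}
\mathcal F(g)=\Vol(g)+\frac{(1-\sigma)\sigma^{-k}}{k-1}\int g^{1-k},\\
\mathcal M(g)=\det(\nabla^2g+gI)-(1-\sigma)(\sigma g)^{-k}.
\end{gather*}
Since $1/k=\frac\alpha{1-\alpha}$, the zeros of $\mathcal M$ are shrinkers of the $\frac\alpha{1-\alpha}$-GCF. By \eqref{eq:level} and Lemma \ref{lem:growth},
\begin{equation}\label{eq:geq}
\det(\nabla^2g+gI)=z^{-k-1}\big((1-\sigma)z-z_s\big)+O(e^{-\e s})
\end{equation}
in $C^1$, and $\Vol(g)=\frac1{k-1}\int z^{1-k}+O(e^{-\e s})$. The last identity allows us to write
\[
E=\lambda\Vol(g)+\int\Big[\frac{\lambda\sigma}kgz^{-k}-\frac\lambda{k-1}z^{1-k}+\frac{\sigma^{-k}}{k-1}g^{1-k}\Big]+O(e^{-\e s}).
\]
The bracket has zero $z$-derivative at $z=\sigma g$. Evaluating it there, with $1-\lambda\sigma/k=\lambda(1-\sigma)$, gives
\begin{equation}\label{eq:EF}
E=\lambda\mathcal F(g)+O(\|g_s\|^2+e^{-\e s}).
\end{equation}

By \eqref{eq:mono}, $E$ has a limit $E_\infty$, and
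\[
J(s):=\int_s^\infty\|g_s\|^2ds+e^{-\e s}\le C\big(|E(s)-E_\infty|+e^{-\e s}\big).
\]
Put $\Delta(s)=J(s-1)-J(s+1)$, which tends to $0$. For every $\delta>0$, interpolation with the bounds of Lemma \ref{lem:growth} gives $\|g_s\|_{C^2([s-1,s+1]\times\Sp^{n-1})}\le C_\delta\Delta^{1/2-\delta}$. By \eqref{eq:geq},
\[
\|\mathcal M(g)\|_{C^1}\le C_\delta\Delta^{1/2-\delta}.
\]
So the limit points of $g(s,\cdot)$ form a compact set of zeros of $\mathcal M$, on which $\lambda\mathcal F=E_\infty$.

Near each such zero $g_0$ we have the \L ojasiewicz--Simon inequality
\begin{equation}\label{eq:LS}
|\mathcal F(g)-\mathcal F(g_0)|\le C\|\mathcal M(g)\|_{C^{0,1/2}}^{1+\vartheta}\qquad\text{for some }\vartheta\in(0,1].
\end{equation}
We recall the reduction of \cite{Si}. The linearization of $\mathcal M$ at $g_0$ is elliptic and self-adjoint. Let $\Pi$ be the projection onto its kernel. Then $\mathcal M+\Pi:C^{2,1/2}\to C^{0,1/2}$ has an analytic local inverse $\Psi$. The function $\hat g=\Psi(\Pi g)$ satisfies $\|g-\hat g\|_{C^{2,1/2}}\le C\|\mathcal M(g)\|_{C^{0,1/2}}$. So replacing $g$ by $\hat g$ changes $\mathcal M$ by $O(\|\mathcal M(g)\|_{C^{0,1/2}})$ and $\mathcal F$ by the square of this. The finite-dimensional \L ojasiewicz inequality for $\mathcal F\circ\Psi$ on the kernel gives \eqref{eq:LS}.

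By compactness, \eqref{eq:LS} applies to $g(s,\cdot)$ for all large $s$, with uniform constants. Choose $\delta$ so small that $\eta=(\frac12-\delta)(1+\vartheta)>\frac12$. With \eqref{eq:EF} we obtain $J(s)\le C\Delta(s)^\eta$, and hence
\[
J(s+1)^{1/\eta}\le C\big(J(s-1)-J(s+1)\big).
\]
Thus $J^{1-1/\eta}$ increases by a fixed amount over each interval of length two. So $J(s)\le Cs^{-\eta/(1-\eta)}$, where $\eta/(1-\eta)>1$. The Cauchy--Schwarz inequality on dyadic intervals gives $\int^\infty\|g_s\|\,ds<\infty$. Therefore $g(s,\cdot)$ converges in $L^2$, and hence smoothly, to a zero of $\mathcal M$.
\end{proof}

\section{Proofs of Theorems \ref{thm:near} and \ref{thm:cyl}}\label{sec:high}

\subsection{Powers near the affine-critical one}

Let $v$ and $\hat v$ be normalized entire solutions, with $v$ unconditional. Let $U_h$ be the sections of $v$, and put $\Theta(h)=h^{-1}\sup_{U_h}|\hat v-v|$.

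\begin{lemma}[Three sections]\label{lem:three}
There are $\Lambda>1$ and $\e>0$, depending only on $n$, with the following property. If $|q|\le\e$ and $0<\Lambda^{1/4}\Theta(h/\Lambda)\le\Theta(h)\le1$, then $\Lambda^{1/4}\Theta(h)\le\Theta(\Lambda h)\le1$.
\end{lemma}

\begin{proof}
We fix $\Lambda$ at the end. Suppose that there are counterexamples with $q_j\to0$. Let $a_1\ge\dots\ge a_n$ be the semi-axes of $U_h$. Rescale both functions by $v\mapsto h^{-1}v(a_1x_1,\dots,a_nx_n)$, and call them $v_j,\hat v_j$. Now $h=1$, and their common right-hand side is $f_j=c_jP_j^{-q_j/2}$, where
\[
\min\{1,x_1^2\}\le P_j:=\frac{1+\sum a_i^2x_i^2}{1+a_1^2}\le\max\{1,|x|^2\}.
\]
By Lemma \ref{lem:sections}, $c_j\asymp1$. So along a subsequence $f_j$ tends to a positive constant in $L^1_{\rm loc}$, and smoothly off $\{x_1=0\}$.

\smallskip
\emph{Step 1: the limits.} By \eqref{eq:doubling}, $v_j$ and $\hat v_j$ are locally bounded. By the J\"orgens--Calabi--Pogorelov theorem, they subconverge to $|x|^2$ and to a quadratic form $Q$. For each fixed $h$, $\Theta_j(h)\to\max_{B_1}|Q-|x|^2|$. The hypothesis forces this limit to be zero. In particular $\Theta_j(\Lambda)\le1$ for large $j$, so we must have $\Theta_j(\Lambda)<\Lambda^{1/4}\Theta_j(1)$. The function $w_j=(\hat v_j-v_j)/\Theta_j(1)$ therefore satisfies
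\begin{equation}\label{eq:three}
\sup_{U_{1/\Lambda}}|w_j|\le\Lambda^{-5/4},\qquad\sup_{U_1}|w_j|=1,\qquad\sup_{U_\Lambda}|w_j|\le\Lambda^{5/4}.
\end{equation}

\emph{Step 2: a harmonic limit.} We have $A_j^{ik}\p_{ik}w_j=0$, where
\[
A_j=\int_0^1\operatorname{cof}D^2\big((1-\tau)v_j+\tau\hat v_j\big)\,d\tau
\]
is positive definite and divergence free. Off $\{x_1=0\}$, $A_j\to2^{n-1}I$ smoothly. So along a subsequence $w_j$ converges there to a bounded function $w$ on $B_{\sqrt\Lambda}$.

The trace of $\operatorname{cof}D^2\phi$ is the coefficient of $s$ in $\det(D^2\phi+sI)$. Hence $\operatorname{tr}A_j$ converges weakly to the constant $2^{n-1}n$, by the weak continuity of Monge--Amp\`ere measures. Being nonnegative and convergent almost everywhere, it converges in $L^1_{\rm loc}$, and then so does $A_j$. Passing to the limit in $\int w_jA_j^{ik}\p_{ik}\chi=0$ for test functions $\chi$, we find that $w$ is harmonic.

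\smallskip
\emph{Step 3: the convergence is locally uniform.} We use a sliding argument as in \cite{Sa}. Suppose that $x_j\to x_0\in B_{\sqrt\Lambda}$ and $w_j(x_j)\ge w(x_0)+3\delta$. Choose a small ball $B=B_\rho(x_0)$ on which $w\le w(x_0)+\delta$. Put $F_j=v_j-w_j/L$, where $L\rho^2=4\Lambda^{5/4}$.

Recall that $v_j\to|x|^2$. Comparing with the value at $x_j$, we find $\eta>0$ with the following property. For large $j$ and all $y\in B_\eta(2x_0)$, the minimum of $F_j-y\cdot x$ over $\overline B$ is attained at an interior point where $w_j\ge w(x_0)+2\delta$.

The arithmetic-geometric mean inequality gives $v_j^{ik}\p_{ik}\hat v_j\ge n$, so $v_j^{ik}\p_{ik}F_j\le n$. At the minimum points $D^2F_j\ge0$, and hence $\det D^2F_j\le f_j$. By the area formula,
\[
|B_\eta|\le\int_{B\cap\{w_j\ge w+\delta\}}f_j\,dx\to0,
\]
a contradiction. The same argument with $\hat v_j$ applies to $-w_j$.

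\smallskip
\emph{Step 4: conclusion.} The bounds \eqref{eq:three} pass to $w$ on the balls of radii $\Lambda^{-1/2}$, $1$ and $\Lambda^{1/2}$. By interior estimates, the first bounds the derivatives of $w$ of order at most two at the origin by $C\Lambda^{-1/4}$. The last gives $|D^3w|\le C\Lambda^{-1/4}$ on $B_1$. So $1=\sup_{B_1}|w|\le C(n)\Lambda^{-1/4}$, which is false for large $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:near}]
Let $|q|\le\min\{\e,\frac12\}$ and let $A\in\mathcal P_n$. After a rotation $A$ is diagonal, and Lemma \ref{lem:box} gives an unconditional $v$ with $D^2v(0)=A$. Suppose that $\hat v\ne v$ is another normalized entire solution with this Hessian.

By analyticity, $\hat v-v$ vanishes at the origin to a finite order $d\ge3$. As $h\to0$, we have $\Theta(h)\to0$ and $\Theta(h)/\Theta(h/\Lambda)\to\Lambda^{(d-2)/2}>\Lambda^{1/4}$. So Lemma \ref{lem:three} can be iterated from a small $h$. It gives $\Lambda^{i/4}\Theta(h)\le1$ for all $i$, which is impossible. The homeomorphism follows as in the proof of Theorem \ref{thm:main}.
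\end{proof}

\subsection{Translators over cylinders}

\begin{proof}[Proof of Theorem \ref{thm:cyl}]
Write $x=(x',z)$ and $\zz=\sqrt{1+z^2}$, and let $\omega\subset B_d$. Here $\kappa:=q-n+1\in(0,1)$, and $\int f\,dx'=c\zz^{-\kappa}$. Put $G(z)=|\omega|^{-1}\mu(\R^{n-1}\times(0,z))$.

\smallskip
\emph{Step 1: approximate solutions.} Let $v=v_j$, with $v(0)=0$, be the Brenier--McCann potential transporting $\mu$ on $\R^{n-1}\times(-j,j)$ to Lebesgue measure on $\omega\times(-G(j),G(j))$. It is even in $z$. Since the target is convex, $v$ is an Alexandrov solution whose subgradients lie in the closed target and cover it up to a null set; see \cite{CF}.

Extend $v$ to $\R^n$ so that $v\mp G(j)z$ is even about $z=\pm j$. The extension is convex, because $|v_z|\le G(j)$ in the original slab. The images of the open reflected slabs cover $\omega\times\R$ up to a null set, so the interfaces carry no mass. Thus the extension has a positive Lipschitz right-hand side on $\R^n$, and it is strictly convex and $C^2$. It satisfies $Dv(\R^n)=\omega\times\R$, and $v_z=G(j)$ on $\{z=j\}$.

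On $\omega\times[-j,j]$, let $\phi(y,z)=\max_{x'}\big(x'\cdot y-v(x',z)\big)$. It is convex in $y$, and concave and even in $z$. Moreover,
\begin{equation}\label{eq:partial}
-\phi_{zz}=f(D_y\phi,z)\det D^2_y\phi,\qquad\phi_z(y,j)=-G(j),\qquad-\int_\omega\phi_z\,dy=|\omega|G(z),
\end{equation}
the last for $z\ge0$.

\smallskip
\emph{Step 2: a reference function.} Let $P_0(z)$ be the average of $v(\zz x',z)$ over $|x'|<1$. Then $v(0,z)\le P_0\le v(0,z)+d\zz$ and $P_0'(j)\le G(j)+d$.

In $P_0''$, the term containing $\zz''$ has nonnegative average by convexity. The other term is $D^2v$ applied to a vector with last component $1$, so it is at least $f/\det D^2_{x'}v$. Since $\int\det D^2_{x'}v\,dx'=|\omega|$, the Cauchy--Schwarz inequality gives $P_0''\ge2c_0\zz^{-\kappa}$, with $c_0>0$ independent of $j$.

Subtract from $P_0$ the even function which vanishes at $0$ and has second derivative $c_0\zz^{-\kappa}$. Call the result $P$, and put $\psi=\phi+P$. As $\kappa<1$, for large $j$ we have $\psi_z(y,j)<0$. Also
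\begin{equation}\label{eq:psi}
\psi\le2d|D_y\phi|+d\zz,\qquad\psi_{zz}\ge c_0\zz^{-\kappa}-f(D_y\phi,z)\det D_y^2\phi .
\end{equation}

\emph{Step 3: the barrier.} Let $\chi\in C_c^\infty(\omega)$ with $0\le\chi\le1$, and let $L\ge1+2d$. On $\{\chi>0\}\times[-j,j]$, define
\[
A=L\chi^{-2n/\kappa},\qquad Z=\big(z^2+A^{4/(1-\kappa)}\big)^{1/2},\qquad\Psi=AZ .
\]
Then $\Psi\ge A\zz$ and $|D_y^2\Psi|\le C\chi^{-2}\Psi$, with $C$ independent of $L$ and $j$. Also $\Psi_{zz}\le A/Z\le L^{-(1-\kappa)/2}\zz^{-\kappa}$.

Suppose that $\psi-\Psi$ has a positive maximum. It is not attained at $z=\pm j$, since $\psi_z<0<\Psi_z$ at $z=j$. At the maximum point, $0<D_y^2\phi\le D^2_y\Psi$, and $|D_y\phi|\ge\Psi/(4d)$ by \eqref{eq:psi}. Hence
\[
f(D_y\phi,z)\det D_y^2\phi\le C\Psi^{-\kappa}\chi^{-2(n-1)}\le CL^{-\kappa}\zz^{-\kappa}.
\]
For large $L$, this and \eqref{eq:psi} give $(\psi-\Psi)_{zz}>0$, a contradiction. Thus $\psi\le\Psi$. Consequently $\phi(y,z)+v(0,z)$ is bounded above on compact subsets of $\omega\times\R$, uniformly in $j$.

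\smallskip
\emph{Step 4: the limit.} Fix $z>0$ and a ball $B\Subset\omega$. Since $\phi(y,0)\ge0$, for $y\in B$ we have
\[
v(0,z)-C\le\phi(y,0)-\phi(y,z)\le-z\phi_z(y,z).
\]
Integrating over $B$ and using \eqref{eq:partial}, we bound $v(0,z)$. As $|D_{x'}v|\le d$, the functions $v_j$ subconverge to an entire solution $v$.

Its gradient image $\Omega$ is convex, symmetric in $y_n$, of infinite volume, and contained in $\omega\times\R$. By Step 3, $v^*$ is finite on $\omega\times\{0\}$. Hence $\Omega=\omega\times\R$, and $v^*$ is the required profile.

Finally, the construction preserves the symmetries of $\omega$. If $\omega$ is a regular simplex centred at the origin, then $Dv(0)=0$ and $D^2v(0)$ is invariant under $O(n-1)$. Rotating the translator by elements of $O(n-1)$ therefore changes its domain, but not its tip or its second fundamental form there.
\end{proof}

\appendix
\section{A nodal lemma}

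The following is a form of Rad\'o's classical lemma which is stable under limits.

\begin{lemma}\label{lem:nodal}
Let $k\ge1$, and let $D_j\subset\R^2$ be bounded convex domains containing a fixed disc about $x_0$. Let $w_j\in C(\overline{D_j})\cap C^2(D_j)$ converge uniformly on this disc to a real analytic function $w\not\equiv0$. Suppose that each of $w_j$ and $w$ solves an equation $a^{il}\p_{il}w=0$ with continuous positive definite coefficients. If $\{w_j<-\delta\}\cap\p D_j$ has at most $k$ components for all $j$ and all $\delta>0$, then $w$ vanishes at $x_0$ to order at most $k$.
\end{lemma}

\begin{proof}
Suppose that the order is $d\ge k+1$. The leading Taylor polynomial is harmonic in suitable linear coordinates. So there are points $P_1,Q_1,\dots,P_d,Q_d$, in cyclic order about $x_0$, with $w<0$ on the segments $(x_0,P_i]$ and $w>0$ on the segments $(x_0,Q_i]$. Choose $\delta$ with $|w|>2\delta$ at these $2d$ points, and $j$ with $|w_j-w|<\delta$ on the disc.

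By the minimum principle, the component of $\{w_j<-\delta\}$ in $\overline{D_j}$ containing $P_i$ meets $\p D_j$. Hence two of the points, say $P$ and $P'$, are joined by a path in this set. With the segments to $x_0$, the path forms a closed curve $\Gamma$ on which $w_j<\delta$.

Choose $Q$ and $Q'$ among the $Q_i$, one in each of the two sectors bounded by the rays through $P$ and $P'$. On $[x_0,Q]$ and $[x_0,Q']$ we have $w_j>-\delta$, so $\Gamma$ meets these segments only at $x_0$. Thus the winding numbers of $\Gamma$ about $Q$ and $Q'$ differ by one. One of the two points therefore lies in a bounded component of $\R^2\setminus\Gamma$, which is contained in $D_j$. The maximum principle gives $w_j\le\delta$ at that point, a contradiction.
\end{proof}

\end{document}
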